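\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{set-up}[theorem]{Set-up}

\newcommand*{\QEDA}{\hfill\ensuremath{\blacksquare}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Asymptotically maximal $A_n$ singularities]{Asymptotically maximal $A_n$ singularities of curves of given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
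In this article we determine the asymptotic size of the largest $A_n$ singularity of a complex plane curve of degree $d$. The largest $n$ was known to lie asymptotically between $\frac{7}{12}d^2$ and $\frac34d^2$. We show that it equals $\frac34d^2+O(d)$. Our curves are explicit, and are obtained by evaluating a quadratic form on the three sheets of a triple cover of the plane. The construction also shows that the least degree of an irreducible plane curve whose only singular point is of type $A_n$ is $2\sqrt{n/3}+O(n^{1/4})$. On an arbitrary smooth projective surface with an ample divisor $L$, the largest $A_n$ singularity of a member of $|dL|$ has $n$ asymptotic to $\frac34L^2d^2$.
\end{abstract}

\maketitle

\section{Introduction}

Which singularities can occur on a plane curve of a given degree is one of the oldest questions about algebraic curves. Restrictions come from topology and Hodge theory, most notably from the semicontinuity of the spectrum (see \cite{Var83}). Constructions come from deformation theory, patchworking and branched coverings (see \cite{GLS98}, \cite{Los99}, \cite{Per82}, and the survey \cite{GS21}). The question is tied to the adjacency of singularities, to surfaces with large Picard number (see \cite{Per82}) and to cobordisms between torus links (see \cite{Fel16}).

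\smallskip

The basic case is that of one double point. A curve has a singularity of type $A_n$ at a point if it is given there by $y^2=x^{n+1}$ in local analytic coordinates. Already in this case the known restrictions and constructions differ in their leading terms. We consider the following questions over $\CC$.

\begin{itemize}
\item[(1)] Let $A(d)$ be the largest $n$ such that some reduced plane curve of degree $d$ has a point of type $A_n$. Does $A(d)/d^2$ converge, and to what limit?
\end{itemize}

A count of parameters suggests the value $\frac12$. Gusein-Zade and Nekhoroshev \cite{GZN00} proved the upper bound $\frac34$, and showed that the count of parameters is misleading by attaining $\frac{15}{28}$. Cassou-Nogu\`es and Luengo \cite{CL00} improved this to $8-4\sqrt3$. The best published lower bound known to us is $\frac7{12}$, due to Orevkov \cite{Ore12}.

\smallskip

Question (1) allows further singular points, and concerns only one value of $n$ in each degree. Since the curves in question are superabundant, there is no general way to smooth the other points or to lower $n$ without raising the degree substantially. Thus the existence problem in the form studied in \cite{GLS98} and \cite{Los99} is a separate question.

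\begin{itemize}
\item[(2)] Let $s(n)$ be the least degree of an irreducible plane curve that has exactly one singular point, this point being of type $A_n$. Does $s(n)/\sqrt n$ converge, and to what limit?
\end{itemize}

Lossen's construction \cite{Los99} gives $s(n)\le 2\sqrt n+O(1)$. Our main theorem answers both questions.

\begin{theorem}\label{intro}(see Theorem \ref{plane} and Corollary \ref{least degree})
\begin{itemize}
\item[(1)] For every $d\geq 8$,
$$3\left(\lfloor d/2\rfloor-1\right)^2-1\ \le\ A(d)\ \le\ 3\lceil d/2\rceil\left(\lceil d/2\rceil-1\right)+1 .$$
In particular $A(d)=\frac34d^2+O(d)$.
\item[(2)] As $n\to\infty$, we have $s(n)=2\sqrt{n/3}+O(n^{1/4})$.
\end{itemize}
\end{theorem}

The upper bound in (1) is known, and our contribution is the construction of the curves. Their equations are values of the following quadratic form.

\begin{definition}\label{form}
Let $u,v,w$ be elements of a commutative ring $R$, and put
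$$g(T)=T(T-u)(T-v)-w .$$
Let $\Tr$ be the trace of the free $R$-algebra $R[T]/(g)$. For $x\in R[T]$ we set
$$Q(x)=2\Tr(x^2)-\Tr(x)^2\in R .$$
If $x_1,x_2,x_3$ are the values of $x$ at the three roots of $g$, then
\begin{equation}\label{Q}
Q(x)=x_1^2+x_2^2+x_3^2-2(x_1x_2+x_1x_3+x_2x_3)=(x_3-x_1-x_2)^2-4x_1x_2 .
\end{equation}
\end{definition}

The construction proceeds as follows (see Theorem \ref{main} and Corollary \ref{Fa}).

\begin{itemize}
\item[(a)] Take sections $u,v$ of a line bundle on a surface and a section $w$ of its cube. The equation $g=0$ defines a triple cover. Over the curve $w=0$ it splits into the sheets $T=0$, $T=u$ and $T=v$.
\item[(b)] Arrange that $w=0$ is smooth at a point where $v\ne0$, and meets $u=0$ there with a large multiplicity $e$.
\item[(c)] Take $x=T^a(T-v)$. Along $w=0$ it vanishes to the orders $a$, $0$ and $1$ on the three sheets. As a result, $x_3-x_1-x_2=0$ is a smooth germ having contact of order $ea$ with $w=0$.
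\item[(d)] Observe that $x_1x_2$ is locally a unit multiple of $w^a$. By \eqref{Q}, the curve $Q(x)=0$ then has a point of type $A_{ea^2-1}$.
\end{itemize}

The essential point is (c). The cover is not assumed to be Galois, but the splitting over $w=0$ lets us treat its three sheets differently, while $Q(x)$ is still defined on the base. In the plane one can take $e=3$, and $Q(x)$ has degree $2a+2$. This accounts for the constant $\frac34$.

\smallskip

Nothing in (a)--(d) is special to the plane, and the constant turns out to be the same on all surfaces.

\begin{corollary}(see Theorem \ref{surfaces}) \textbf{\underline{Curves on polarized surfaces.}}
Let $L$ be an ample divisor on a smooth complex projective surface. The largest $n$ such that a member of $|dL|$ has a point of type $A_n$ is $\frac34L^2d^2+O(d^{3/2})$. The same holds if the position of the point is prescribed.
\end{corollary}

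\begin{corollary}(see Corollary \ref{adjacency}) \textbf{\underline{Deformations of ordinary multiple points.}}
For every $d\ge8$, some ordinary $d$-fold point of a plane curve deforms to a singularity of type $A_n$ with $n=3(\lfloor d/2\rfloor-1)^2-1$.
\end{corollary}

Two ingredients of the construction come from earlier work. The form \eqref{Q} is the equation of a conic tangent to the three coordinate lines. Persson \cite{Per82} pulled this conic back by the $k$-th power map of $\PP^2$. He obtained curves of degree $2k$ with $3k$ points of type $A_{k-1}$, so the constant $\frac34$ was known to be sharp for the \emph{sum} of the Milnor numbers of many double points. What is new here is that the Milnor number is concentrated at one point. The second ingredient is to enlarge a singularity by a covering that is totally ramified at it, as in (b). This device is used in \cite{Ore12}, and a search for good curves to which it can be applied is carried out in \cite{Sch}. There the covering is applied to a fixed curve of small degree, whereas we use an infinite sequence of curves.

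\smallskip

Larger singularities were known in other categories. Orevkov \cite{Ore12} reached $\frac23d^2$ with pseudoholomorphic curves. In characteristic $2$, Koll\'ar \cite{Kol26} gives curves that violate the complex upper bound, for instance an octic with a point of type $A_{42}$. We do not determine the exact value of $A(d)$: the two bounds in Theorem \ref{intro} (1) differ by a term linear in $d$.

\smallskip

The article is organized as follows. Section \ref{main results} contains the upper bound and the local computation, Theorem \ref{main}, on which all the constructions rest. Section \ref{section surfaces} applies it to polarized surfaces and Section \ref{section plane} to the plane. In Section \ref{section irreducible} we let $x$ vary in order to remove all other singular points and to reach every large $n$.

\section{Main Results}\label{main results}

The ground field is $\CC$. For a point of a smooth surface, $\OO$ denotes the ring of germs of holomorphic functions and $\mm$ its maximal ideal. If $\Gamma$ is a smooth curve germ, $\ord_\Gamma$ is the order of vanishing of the restriction to $\Gamma$. A divisor with a point of type $A_n$ is allowed to have multiple components away from that point. We first record how we recognize the type of a double point.

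\begin{lemma}\label{recognition}
Let $(z,\eta)$ be local coordinates and let $\Gamma=\{\eta=0\}$. Let $G_1,\dots,G_r\in\OO$ have finite orders $n_i=\ord_\Gamma G_i$, and put $N=n_1+\dots+n_r$. If $2n_i<N$ for all $i$, then $\eta^2-G_1\cdots G_r$ defines a singularity of type $A_{N-1}$.
\end{lemma}

\noindent\textit{Proof.} The hypothesis forces $N\ge3$. Give $z$ the weight $2$ and $\eta$ the weight $N$. Every term of $G_i$ divisible by $\eta$ has weight at least $N>2n_i$. So the part of lowest weight of $G_i$ is a nonzero multiple of $z^{n_i}$, and
$$\eta^2-G_1\cdots G_r=\eta^2-\lambda z^N+(\text{terms of weight}>2N),\qquad \lambda\neq0 .$$
This germ is semiquasihomogeneous, so its Milnor number is that of $\eta^2-\lambda z^N$, namely $N-1$. A curve germ of multiplicity two with Milnor number $N-1$ is of type $A_{N-1}$. \QEDA

\medskip

The next lemma is the standard signature bound (for the plane, compare \cite{GZN00}). We prove it because we need it on an arbitrary surface.

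\begin{lemma}\label{upper}
Let $S$ be a smooth projective surface, with topological Euler characteristic $\chi(S)$ and signature $\tau(S)$. Let $M$ be an ample divisor such that $|2M|$ is base point free. If a member of $|2M|$ has a point of type $A_n$, then
$$n\le 3M^2+M\cdot K_S+\chi(S)-\tau(S)+b_1(S)-1 .$$
\end{lemma}

\noindent\textit{Proof.} Let $\sigma_0$ be an equation of the given member and let $o$ be its point of type $A_n$. Let $\sigma_1$ define a smooth member of $|2M|$ not containing $o$. For small $t\ne0$ the curve $C=\{\sigma_0=t\sigma_1\}$ is smooth. Let $Y\to S$ be the double cover determined by $M$ and branched along $C$.

Over a neighborhood of $o$, the surface $Y$ is given by $y^2=\sigma_0/\sigma_1-t$. Hence $Y$ contains the Milnor fiber of a surface singularity of type $A_n$. The intersection form of this fiber is negative definite of rank $n$, so $n\le b_2^-(Y)$.

The usual formulas for double covers give
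$$\chi(Y)=2\chi(S)+2M\cdot(2M+K_S),\qquad \tau(Y)=2\tau(S)-2M^2 .$$
Moreover $b_1(Y)=b_1(S)$, since $H^1(\OO_S(-M))=0$ by Kodaira vanishing. The lemma follows from $2b_2^-(Y)=\chi(Y)-2+2b_1(Y)-\tau(Y)$. \QEDA

\medskip

We now study the form $Q$ near a point where $u=w=0$ and $v=1$.

\begin{set-up}\label{setup}
Let $(z,w)$ be local coordinates. Let $u\in\mm$ be such that $u(z,0)$ has finite order $e$, and let $v=1$. Modulo $\mm$ we have $g=T^2(T-1)$. By Hensel's lemma,
\begin{equation}\label{factorization}
T(T-u)(T-1)-w=(T^2-sT+p)(T-\gamma)
\end{equation}
with $s,\,p,\,\gamma-1\in\mm$. We write $\alpha,\beta$ for the roots of the quadratic factor. Symmetric polynomials in $\alpha,\beta$ with coefficients in $\OO$ are elements of $\OO$.
\end{set-up}

\begin{lemma}\label{roots}
In Set-up \ref{setup}:
\begin{itemize}
\item[(1)] $p$ and $\gamma-1$ are unit multiples of $w$, and $s\equiv u \pmod w$;
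\item[(2)] $x(\alpha)+x(\beta)\in\mm^2$ for every $x\in T^3\OO[T]$.
\end{itemize}
\end{lemma}

\noindent\textit{Proof.} Putting $T=0$ and $T=1$ in \eqref{factorization} gives $w=p\gamma$ and $w=(1-s+p)(\gamma-1)$. Comparing the coefficients of $T^2$ gives $s=u-(\gamma-1)$. This proves (1).

The power sum $\alpha^k+\beta^k$ is a linear combination of monomials $s^ip^j$ with $i+2j=k$. For $k\ge3$ each of them has $i+j\geq2$. This proves (2). \QEDA

\medskip

The following theorem is the source of all the singular points in this article.

\begin{theorem}\label{main}
In Set-up \ref{setup}, let $a\ge3$ and
$$x=T^a(T-1)\,y,\qquad y\in\OO[T].$$
Assume that $y(1)$ is a unit, and that the restriction of $x(u)$ to the curve $w=0$ has finite order $c$. Put
$$\eta=x(\gamma)-x(\alpha)-x(\beta),\qquad \nu=y(\alpha)\,y(\beta).$$
Then:
\begin{itemize}
\item[(1)] $(z,\eta)$ is a system of local coordinates. On the curve $\Gamma=\{\eta=0\}$ we have
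$$\ord_\Gamma w=\ord_\Gamma p=c,\qquad \ord_\Gamma u=\ord_\Gamma s=e .$$
\item[(2)] If $\ord_\Gamma\nu<ac$, then $Q(x)$ defines a singularity of type $A_{N-1}$, where $N=ac+\ord_\Gamma\nu$.
\end{itemize}
\end{theorem}

\noindent\textit{Proof.} \underline{Step 1. The curve $\Gamma$ is smooth.} The germ $x(\gamma)=\gamma^a(\gamma-1)y(\gamma)$ is a unit multiple of $w$ by Lemma \ref{roots} (1). Also $x(\alpha)+x(\beta)\in\mm^2$ by Lemma \ref{roots} (2). So $\eta$ is congruent modulo $\mm^2$ to a nonzero constant multiple of $w$, and $(z,\eta)$ is a coordinate system.

\smallskip

\underline{Step 2. Orders along $\Gamma$.} On the curve $w=0$ we have $\gamma=1$ and $\{\alpha,\beta\}=\{0,u\}$. Since $x(0)=x(1)=0$, we get $\eta\equiv-x(u)\pmod w$. Thus the smooth curves $\eta=0$ and $w=0$ have intersection multiplicity $c$, that is, $\ord_\Gamma w=c$.

As $u^a$ divides $x(u)$, we have $c\ge ae>e$. Both $u$ and $s$ are congruent to $u(z,0)$ modulo $w$, and $z$ is a coordinate on $\Gamma$. So both have order $e$ on $\Gamma$. Finally $p$ is a unit multiple of $w$. This proves (1).

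\smallskip

\underline{Step 3. The type of the singularity.} By \eqref{Q},
$$Q(x)=\eta^2-4x(\alpha)x(\beta)=\eta^2-4(1-s+p)\,p^a\,\nu .$$
The last term is the product of a unit, of $a$ factors of order $c$ on $\Gamma$, and of $\nu$. These orders add up to $N$. We have $2c<N$ because $a\ge3$, and $2\ord_\Gamma\nu<N$ by the hypothesis of (2). Lemma \ref{recognition} now gives (2). \QEDA

\medskip

Regard $u,v,w$ as indeterminates of weights $1,1,3$, and define
$$F_a(u,v,w)=Q\big(T^a(T-v)\big)\in\mathbb{Z}[u,v,w].$$
If $T$ is given weight $1$, then $g$ is weighted homogeneous. Hence $F_a$ is weighted homogeneous of degree $2a+2$.

\begin{corollary}\label{Fa}
Let $u,w\in\mm$. Assume that $dw\ne0$ at the given point, and that $u=0$ and $w=0$ have finite intersection multiplicity $e$. Then, for $a\ge3$, the germ $F_a(u,1,w)$ defines a singularity of type $A_{ea^2-1}$.
\end{corollary}

\noindent\textit{Proof.} Complete $w$ to a coordinate system and apply Theorem \ref{main} with $y=1$. Here $c=ae$ and $\nu=1$. \QEDA

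\begin{example}
For $a=3$ one computes
$$F_3(u,1,w)=(1-4u+8u^2)\,w^2+2u^3(1-3u+4u^2)\,w+u^6(1-u)^2 .$$
Its discriminant with respect to $w$ is $16u^9(2u-1)$. So the origin of the $(u,w)$-plane is a point of type $A_8$, in agreement with Corollary \ref{Fa} for $e=1$.
\end{example}

\section{Double points of curves on polarized surfaces}\label{section surfaces}

In this section we substitute sections of line bundles for $u,v,w$. By Corollary \ref{Fa}, it suffices to concentrate almost all of the intersection of $u=0$ and $w=0$ at one point.

\begin{theorem}\label{surfaces}
Let $L$ be an ample divisor on a smooth projective surface $S$. There is a constant $\kappa$ such that the following hold for all large $d$.
\begin{itemize}
\item[(1)] If a member of $|dL|$ has a point of type $A_n$, then $n\le\frac34L^2d^2+\kappa d$.
\item[(2)] For every $o\in S$, some member of $|dL|$ has at $o$ a point of type $A_n$ with $n\ge\frac34L^2d^2-\kappa d^{3/2}$.
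\end{itemize}
\end{theorem}

\noindent\textit{Proof.} Fix $d_0\geq1$ such that $mL$ is very ample and $H^1(\OO_S(mL))=0$ for all $m\ge d_0$.

To prove (1), choose $m\in\{d_0,d_0+1\}$ with $d+m$ even. Add to the given divisor a member of $|mL|$ that avoids the singular point, and apply Lemma \ref{upper} with $M=\frac{d+m}{2}L$.

We turn to (2). Let $B\in|d_0L|$ be a smooth irreducible curve through $o$, with equation $\sigma$ and genus $\pi$. The genus does not depend on $o$. Put
$$j=\lfloor\sqrt d\rfloor,\qquad a=\left\lfloor\frac{d-d_0}{2jd_0}\right\rfloor-1 .$$
For large $d$ we have $a\ge3$ and $3jB^2-\pi\ge2$.

Every line bundle of degree $\pi$ on $B$ has a nonzero section. So $\OO_B(3jB)$ has a nonzero section whose order $\mu$ at $o$ is at least $3jB^2-\pi$. Since $H^1(\OO_S((3j-1)B))=0$, it is the restriction of some $w\in H^0(\OO_S(3jB))$. If $dw$ vanishes at $o$, we add to $w$ the product of $\sigma$ and a section of $\OO_S((3j-1)B)$ that is nonzero at $o$. Thus we may assume that $dw\neq0$ at $o$.

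Let $u=\sigma^j$ and choose $v\in H^0(\OO_S(jB))$ with $v(o)\ne0$. The germs $u/v$ and $w/v^3$ satisfy the hypotheses of Corollary \ref{Fa} with $e=j\mu$. Hence the section $F_a(u,v,w)$ of $\OO_S((2a+2)jd_0L)$ defines a divisor with a point of type $A_n$ at $o$, where
$$n+1=a^2j\mu\ \ge\ \tfrac34(2ajd_0)^2L^2-\pi a^2j .$$
Now $2ajd_0=d-O(\sqrt d)$ and $a^2j=O(d^{3/2})$, which gives the required estimate. Finally $d-(2a+2)jd_0\ge d_0$, so adding a divisor that avoids $o$ yields a member of $|dL|$. \QEDA

\section{Double points of plane curves}\label{section plane}

In the plane, a cubic and one of its inflectional tangents already meet at a single point. This gives explicit equations and a linear error term. From now on $(u:v:z)$ are homogeneous coordinates on $\PP^2$, and
\begin{equation}\label{cubic}
w=uv^2-z^3,\qquad o=(0:1:0).
\end{equation}
In the chart $v=1$, the pair $(z,w)$ is a coordinate system at $o$, and $u=z^3+w$. So we are in Set-up \ref{setup} with $e=3$.

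\begin{theorem}\label{plane}
For $a\ge3$, the plane curve
$$F_a(u,\,v,\,uv^2-z^3)=0$$
has degree $2a+2$ and a singularity of type $A_{3a^2-1}$ at $o$. Consequently, for $d\ge8$,
$$3\left(\lfloor d/2\rfloor-1\right)^2-1\ \le\ A(d)\ \le\ 3\lceil d/2\rceil\left(\lceil d/2\rceil-1\right)+1 .$$
\end{theorem}

\noindent\textit{Proof.} The first assertion is Corollary \ref{Fa} with $e=3$. For the lower bound take $a=\lfloor d/2\rfloor-1$. Passing to the reduced curve does not change the germ at $o$, and we can then add general lines until the degree is $d$.

For the upper bound put $k=\lceil d/2\rceil$, and add a general line if $d$ is odd. Lemma \ref{upper} with $M=\OO_{\PP^2}(k)$ gives $n\le3k^2-3k+1$. \QEDA

\medskip

These curves can be shrunk into a neighborhood of one point.

\begin{corollary}\label{adjacency}
For $d\ge8$ there is a binary form of degree $d$ without multiple factors whose singularity at the origin deforms to one of type $A_n$, with $n=3(\lfloor d/2\rfloor-1)^2-1$.
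\end{corollary}

\noindent\textit{Proof.} Take the reduced curve of degree $d$ from the previous proof. Choose affine coordinates $(X,Y)$ centered at $o$ such that the line at infinity is transverse to the curve, and let $f$ be its equation. For $t\ne0$ the polynomial $t^df(X/t,Y/t)$ has a singularity of type $A_n$ at the origin. Its limit at $t=0$ is the leading form of $f$, which has $d$ distinct linear factors. \QEDA

\section{Construction of irreducible plane curves with one singular point}\label{section irreducible}

We keep the notation \eqref{cubic}, and we now make use of the factor $y$ in Theorem \ref{main}. One term of $y$ adjusts the Milnor number at $o$. Another term is general, and makes the curve smooth elsewhere. For the latter we need the rank of $Q$ on the fibers of the triple cover.

\begin{lemma}\label{rank}
For $q\in\PP^2$, choose homogeneous coordinates of $q$ and let $g_q\in\CC[T]$ be the corresponding specialization of $g$. Let $Q_q$ be the quadratic form $Q$ on $\CC[T]/(g_q)$. Then $Q_q\ne0$ for all $q$. For $r=1,2,3$, the set of points where $Q_q$ has rank $r$ has dimension at most $r-1$.
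\end{lemma}

\noindent\textit{Proof.} The form \eqref{Q} has rank $3$. It becomes $x_3^2-4x_1x_3$ when $x_1=x_2$, and $-3x_1^2$ when $x_1=x_2=x_3$. So the rank of $Q_q$ is the number of distinct roots of $g_q$.

There are three distinct roots at $(0:0:1)$, hence also outside a curve. A triple root requires $(u+v)^2=3uv$ and $27w=(u+v)^3$. The first equation defines two lines through $(0:0:1)$, and the second fails at that point. So the two equations have finitely many common solutions. \QEDA

\begin{theorem}\label{one point}
Let $a\ge3$, $m\ge4$, $0\le i\le m-3$ and $\varepsilon\in\{0,1,2\}$. Put $b=a+m$ and $j=3i+\varepsilon$. For a form $h$ of degree $m-2$ in $T,u,v,z$, let
$$y=T^m+(T-u)\left(u^iz^\varepsilon v^{m-1-i-\varepsilon}+Th\right),\qquad x=T^a(T-v)\,y .$$
If $h$ is general, then $C=\{Q(x)=0\}$ is a plane curve of degree $d=2b+2$ whose only singular point is $o$. This point is of type $A_n$, where
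$$n+1=3(a+1)(b-1)+6+j .$$
The curve $C$ is irreducible if $n$ is even or if $n+1>d^2/2$.
\end{theorem}

\noindent\textit{Proof.} The polynomial $x$ is homogeneous of degree $b+1$. So $Q(x)$ is a form of degree $2b+2$ in $u,v,z$.

\smallskip

\underline{Step 1. The singularity at $o$.} We work in the chart $v=1$ and use Theorem \ref{main} with $e=3$. The value of $y(1)$ at $o$ is a fixed constant plus the coefficient of $T^{m-2}$ and the other terms of $h$ evaluated at $(T,u,v,z)=(1,0,1,0)$. It is therefore nonzero for general $h$. Since $y(u)=u^m$, we have $x(u)=u^b(u-1)$, and so $c=3b$.

On $\Gamma$ the functions $s$ and $p$ have orders $3$ and $3b>6$. Hence the restriction of $T^2-sT+p$ to $\Gamma$ splits over $\CC\{z\}$, and we may name its roots so that
$$\ord\beta=3,\qquad \ord\alpha=3b-3 .$$
Then $\alpha-u$ has order $3$. The function $\beta-u=(s-u)-\alpha$ has order $3b-3$, because $w$ divides $s-u$.

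Since $3m<3b-3$, the term $\beta^m$ has the lowest order in $y(\beta)$, so $\ord y(\beta)=3m$. Since $3+j\le3m-4<3b-3$, the term $(\alpha-u)u^iz^\varepsilon$ has the lowest order in $y(\alpha)$, so $\ord y(\alpha)=3+j$. Therefore
$$\ord_\Gamma\nu=3m+3+j\le6m-4<3ab=ac .$$
By Theorem \ref{main} (2), the point $o$ is of type $A_n$ with
$$n+1=3ab+3m+3+j=3(a+1)(b-1)+6+j .$$

\smallskip

\underline{Step 2. The other points of $C$ on the cubic $w=0$.} On this cubic the roots of $g$ are $0,u,v$, and the values of $x$ at them are $0$, $u^b(u-v)$, $0$. So $Q(x)$ restricts to $u^{2b}(u-v)^2$. Apart from $o$, its zeros are the three points $q=(1:1:\zeta)$ with $\zeta^3=1$.

Let $\OO$ and $\mm$ now refer to such a point $q$, in the chart $v=1$. Modulo $\mm$ we have $g=T(T-1)^2$. So $g$ has a root $t_1\in\mm$, and we call the other two roots $t_2,t_3$. The equation $t_1(t_1-u)(t_1-1)=w$ shows that $t_1$ is a unit multiple of $w$. In particular $t_1\notin\mm^2$. As $t_1^a$ divides $x(t_1)$, formula \eqref{Q} gives
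$$Q(x)\equiv\big(x(t_2)-x(t_3)\big)^2=(t_2-t_3)^2\Delta^2\pmod{\mm^2},$$
where $\Delta\in\OO$ is the divided difference of $x$ at $t_2,t_3$. The value $\Delta(q)$ is the value of $\partial x/\partial T$ at $q$ and $T=1$, which is $1$. From $t_2+t_3=u+1-t_1$ and $t_2t_3=u-t_1(t_2+t_3)$ we get
$$(t_2-t_3)^2=(u-1)^2+2(u+1)t_1-3t_1^2\equiv4t_1\pmod{\mm^2}.$$
Thus $Q(x)\notin\mm^2$, and $C$ is smooth at $q$.

\smallskip

\underline{Step 3. The points of $C$ off the cubic.} Let $U=\{w\neq0\}\subset\PP^2$ and let $H$ be the vector space of all forms $h$. For $q\in U$, the elements $T$, $T-u$ and $T-v$ are units of $\CC[T]/(g_q)$, since their product is $w(q)$. As $m-2\ge2$, evaluation at $q$ maps $H$ onto $\CC[T]/(g_q)$. The part of $x$ that depends on $h$ is $T^{a+1}(T-u)(T-v)h$. Hence, if $x_q$ denotes the class of $x$ at $q$, the affine map
\begin{equation}\label{evaluation}
H\longrightarrow\CC[T]/(g_q),\qquad h\longmapsto x_q
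\end{equation}
is surjective.

Let $Z\subset U\times H$ be the subscheme defined by $Q(x)=0$. Let $Z'\subset Z$ be the closed set of pairs $(q,h)$ such that $x_q$ lies in the radical of $Q_q$. By the surjectivity of \eqref{evaluation}, at each point of $Z\setminus Z'$ the derivative of $Q(x)$ along $H$ is nonzero. So $Z\setminus Z'$ is smooth.

If $Q_q$ has rank $r$, the fiber of $Z'$ over $q$ has codimension $r$ in $H$. By Lemma \ref{rank}, it follows that $\dim Z'\le\dim H-1$. So the general fiber of $Z\to H$ does not meet $Z'$, and it is smooth by generic smoothness. This fiber is the scheme $C\cap U$.

\smallskip

\underline{Step 4. Irreducibility.} By Steps 1--3, the curve $C$ is reduced and $o$ is its only singular point. Suppose that $C=C_1\cup C_2$ with curves $C_1,C_2$ of positive degrees and without common components. They can meet only at $o$, so they are the two branches of $C$ there. Then $n$ is odd and
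$$\frac{n+1}{2}=C_1\cdot C_2\le\frac{d^2}{4}.$$
This proves the last assertion. \QEDA

\begin{example}
Take $m=4$, so that $d=2a+10$ and $0\le j\le5$. Then $n=\frac34(d-6)^2+2+j$, and one of the choices $j=4$, $j=5$ makes $n$ even. So in every even degree $d\ge16$ there is an irreducible curve whose only singular point is a cusp of type $A_n$ with $n\ge\frac34(d-6)^2+6$.
\end{example}

It remains to see that the parameters in Theorem \ref{one point} reach every large $n$ at a small cost in the degree.

\begin{corollary}\label{least degree}
As $n\to\infty$, we have $s(n)=2\sqrt{n/3}+O(n^{1/4})$.
\end{corollary}

\noindent\textit{Proof.} The proof of the upper bound in Theorem \ref{plane} is valid in every degree $d$, and gives $n\le\frac34(d^2-1)+1$. Hence $s(n)\ge2\sqrt{(n-1)/3}$.

For the other inequality, let $n$ be large and write $n+1=3\ell+6+\varepsilon$ with $\varepsilon\in\{0,1,2\}$. Put
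$$r=\lfloor\sqrt\ell\rfloor+1,\qquad t=\left\lceil\sqrt{r^2-\ell}\,\right\rceil,\qquad i=\ell-(r^2-t^2).$$
Then $1\le r^2-\ell\le2r-1$, so $1\le t\le\sqrt{2r}+1$. From $(t-1)^2<r^2-\ell\le t^2$ we get $0\le i\le2t-2$. Now set
$$a=r-t-1,\qquad m=2t+2,\qquad b=a+m=r+t+1 .$$
We have $m\ge4$ and $i\le m-3$, and $a\ge3$ because $n$ is large. Moreover
$$3(a+1)(b-1)+6+3i+\varepsilon=3(r^2-t^2+i)+6+\varepsilon=n+1 .$$
By Theorem \ref{one point}, there is a plane curve of degree
$$d=2(r+t+2)=2\sqrt{n/3}+O(n^{1/4})$$
whose only singular point is of type $A_n$. For large $n$ we have $n+1>d^2/2$, so this curve is irreducible. \QEDA

\end{document}
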